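# The sharp Weyl law on curved noncommutative tori, for metrics with one derivative in $L^p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Weyl's law with remainder $O(\lambda^{n-1})$ for all Laplace–Beltrami operators of Ha and Ponge on noncommutative tori. Smoothness is not needed: it suffices that the coefficients be bounded, uniformly elliptic and in $W^{1,p}$ for some $p>1$. This follows from a remainder estimate for arbitrary bounded elliptic coefficients, uniform in the deformation parameter. We deduce the sharp Weyl law for $W^{1,p}$ metrics on ordinary closed manifolds, and we give examples showing optimality.

## 1. Introduction

### Setting

Let $n\ge2$ and let $\theta$ be a real antisymmetric $n\times n$ matrix. Let $M=L^\infty(\mathbb T^n_\theta)$ be the von Neumann algebra of the noncommutative torus, with normalized trace $\tau$ and norms $\|x\|_p=\tau(|x|^p)^{1/p}$. It acts by left multiplication on $\mathcal H=L^2(M,\tau)$, which has the orthonormal basis $U^k=U_1^{k_1}\cdots U_n^{k_n}$, $k\in\mathbb Z^n$. Put $\mathbf 1=U^0$, $D_jU^k=k_jU^k$ and $\alpha_s(x)=e^{is\cdot D}xe^{-is\cdot D}$.

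For $\Lambda\ge1$, a *$\Lambda$-elliptic pair* consists of $a=(a_{ij})\in M_n(M)$ and $\nu\in M$ with
$$\Lambda^{-1}\le a\le\Lambda,\qquad \Lambda^{-1}\le\nu\le\Lambda .$$
Give $\mathcal H$ the inner product $\langle\nu u,v\rangle$. The closed form $\sum\langle a_{ij}D_ju,D_iu\rangle$ on $\bigcap\operatorname{dom}D_j$ then defines a selfadjoint operator with compact resolvent,
$$\Delta=\nu^{-1}\sum D_ia_{ij}D_j .$$
The Laplace–Beltrami operator of Ha and Ponge [HP], for a smooth Hermitian metric $g$ and a smooth density $\nu$, is the case $a_{ij}=\nu^{1/2}g^{ij}\nu^{1/2}$.

Let $N(\lambda)$ be the number of eigenvalues of $\Delta$ smaller than $\lambda^2$. With $a(\xi)=\sum a_{ij}\xi_i\xi_j$, define
$$c(a,\nu)=\frac1n\int_{S^{n-1}}\tau\Big[\big(\nu^{-1/2}a(\xi)\nu^{-1/2}\big)^{-n/2}\Big]d\xi,
\qquad
\omega_p(t)=\max_{x\in\{a_{ij},\nu\}}\ \sup_{|s|\le t}\|\alpha_s(x)-x\|_p .$$

### Previous results

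For smooth coefficients, Ha and Ponge prove that $\Delta$ is elliptic and selfadjoint with discrete spectrum. They also announce that $N(\lambda)\sim c(a,\nu)\lambda^n$. Fathizadeh and Khalkhali [FK] had proved Weyl laws for conformally flat metrics in dimensions 2 and 4.

General leading-order spectral asymptotics have since been obtained in [MSZ, MXZ, P, LZ]. Lee and Ponge [LP] construct complex powers and announce applications to heat traces and Weyl laws. To my knowledge, no power-saving remainder for $N(\lambda)$ was known for general smooth metrics and general $\theta$.

On ordinary closed manifolds, the remainder $O(\lambda^{n-1})$ for smooth metrics is due to Levitan, Avakumović and Hörmander [Hö]. The regularity was lowered to $C^{1,1}$ by Zielinski [Z2] and to $C^{1,\alpha}$ by Ivrii [I]. The best result I know is that of Bronstein and Ivrii [BI], who require first derivatives with modulus of continuity $O(|\log t|^{-1})$; see the survey in [Mi, §1.3]. For $C^s$ coefficients with $s\le1$, the general estimates I know lose a factor $\lambda^\varepsilon$ (as in [Z1]) or a logarithm relative to $\lambda^{n-s}$. These works also treat higher-order operators, which we do not.

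### New results

**Theorem A.** There is $C=C(n,\Lambda)$ such that, for every $\theta$, every $\Lambda$-elliptic pair, every $p\in(1,2]$ and every $\lambda\ge1$,
$$\big|N(\lambda)-c(a,\nu)\lambda^n\big|\le\frac{C}{(p-1)^2}\Big(\lambda^{n-1}+\lambda^n\omega_p(1/\lambda)\Big).$$

**Corollary B.** Let $0<s\le1$.

1. If all $D_la_{ij}$ and $D_l\nu$ lie in $L^p$ for some $p>1$, then
$$N(\lambda)=c(a,\nu)\lambda^n+O(\lambda^{n-1}).$$
In particular, this holds for every Laplace–Beltrami operator of [HP].
2. If $\omega_p(t)=O(t^s)$ for some $p>1$, the remainder is $O(\lambda^{n-s})$.
3. If $\omega_1(t)=O(t^s)$, the remainder is $O(\lambda^{n-s}\log^2\lambda)$.

Parts 1 and 2 are immediate, since $\omega_p(t)=O(t)$ in part 1. For part 3, use $\omega_p\le2\Lambda\,\omega_1^{1/p}$ with $p=1+1/\log\lambda$.

**Theorem C.** Let $X$ be a closed smooth $n$-manifold. Let $g$ be a measurable Riemannian metric, bounded above and below by smooth metrics, whose entries in charts lie in $W^{1,p}_{\rm loc}$ for some $p>1$. Then
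$$N_g(\lambda)=(2\pi)^{-n}|\mathbb B^n|\operatorname{Vol}_g(X)\,\lambda^n+O(\lambda^{n-1}).$$

This covers all Lipschitz metrics, and it allows discontinuous ones.

**Theorem D.** Let $\theta$ be arbitrary.

1. If $n=2$, there is a smooth Riemannian metric on $\mathbb T^2_\theta$ whose remainder is not $o(\lambda)$.
2. For every $n\ge 2$ and $0<s<1$, there is an elliptic pair with $\omega_p(t)=O(t^{s/p})$ for all $1\le p<\infty$ whose remainder is not $o(\lambda^{n-s})$.

So for $s<1$, Corollary B(3) is optimal up to the logarithmic factor, which I do not know to be necessary. Also, the hypothesis "one derivative in some $L^p$, $p>1$" in B(1) cannot be weakened to any smaller number of derivatives.

### Method

We realize $\lambda^{-2}D^*aD-\nu$, up to small errors, as a compression of a direct sum of model operators. Each model is either invertible or monotone under a translation in frequency. After averaging over such translations, the models have bounded local density of states. This lets us measure all errors in $L^p(M)$. A reflection symmetry then cancels the first-order error caused by the compression.

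Several ideas are borrowed. The monotonicity is Ivrii's microhyperbolicity, which we use through almost analytic extensions, as do Dimassi and Sjöstrand [DS]. The density bound is a form of spectral averaging, cf. [CHM]. That compression errors are of second order is the principle behind the Szegő theorems of Laptev and Safarov [LS].

We use two standard inequalities, for $1\le p\le2$, bounded $G,V\ge0$, finite-rank $W\ge0$ and $0\le\zeta\le1$:
$$\operatorname{Tr}(GWG)^p\le\operatorname{Tr}(G^pW^pG^p),\qquad(\zeta V\zeta)^p\le\zeta V^p\zeta.\tag{1}$$
These are the Araki–Lieb–Thirring inequality [A] and the operator Jensen inequality [HaP]. The trace norm is written $\|\cdot\|_{S_1}$.

## 2. Preliminaries

In Sections 2–6, implied constants depend only on $n$ and $\Lambda$, and so do all cutoff functions of the frequency variable. Put
$$h=1/\lambda,\qquad\delta=h+\omega_p(h).$$
We must bound the remainder by $Ch^{-n}\delta(p-1)^{-2}$. By min–max, $N(\lambda)\lesssim h^{-n}$. So we may assume that $\delta$ is smaller than any given constant depending on $n,\Lambda$.

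### Mollification

Fix a Schwartz function $K\ge0$ with integral 1 and Fourier support in the unit ball. For $x\in\{a_{ij},\nu\}$ put $x^\flat=\int K(s)\alpha_{hs}(x)\,ds$.

The pair $(a^\flat,\nu^\flat)$ is $\Lambda$-elliptic, its modulus $\omega_p$ is no larger, and it contains only modes $U^k$ with $|hk|\le1$. We have
$$ihD_jx^\flat=-\int\partial_jK(s)\,(\alpha_{hs}(x)-x)\,ds,\qquad \omega_p(h|s|)\le(1+|s|)\,\omega_p(h).$$
Hence
$$\|x-x^\flat\|_p+\|hD_jx^\flat\|_p\lesssim\delta,\qquad\|hD_jx^\flat\|_\infty\lesssim1,\qquad\|hD_jx^\flat\|_2^2\lesssim\delta.\tag{2}$$

### The Weyl constant

We claim that
$$c(a,\nu)=\int_{\mathbb R^n}\tau\big[1_{(-\infty,0)}(a(\xi)-\nu)\big]d\xi,\qquad|c(a,\nu)-c(a^\flat,\nu^\flat)|\lesssim\delta.\tag{3}$$

For selfadjoint $x\in M$, the number $\tau[1_{(-\infty,0)}(x)]$ is unchanged by $x\mapsto y^*xy$ with $y$ invertible. Indeed, if $e=1_{(-\infty,0)}(y^*xy)$, the range projection of $ye$ is equivalent to $e$ and meets $1_{[0,\infty)}(x)$ trivially. This gives one inequality, and symmetry gives the other. Taking $y=\nu^{-1/2}$ and using polar coordinates proves the identity in (3).

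For the estimate, write the integrand defining $c$ as $\tau[(\nu^{-1}a(\xi))^{-n/2}]$. Apply Cauchy's formula on a fixed contour around $[\Lambda^{-2},\Lambda^2]$, then the resolvent identity and (2).

### Averaging

For $\xi\in\mathbb R^n$ put $P=hD+\xi$. All operators below are built from $M$ and $P$, so they depend on $\xi$. Inside operator formulas, a function $f$ on $\mathbb R^n$ stands for $f(P)$.

Let $\mathbb E$ denote the average over $\xi\in[0,h]^n$. Right multiplication by $U^k$ commutes with $M$ and conjugates $P$ to $P+hk$. Hence $\langle X(\xi)U^k,U^k\rangle=\langle X(\xi+hk)\mathbf 1,\mathbf 1\rangle$ for our families. For $X\ge0$ this gives
$$\mathbb E\operatorname{Tr}X=h^{-n}\int_{\mathbb R^n}\langle X(\xi)\mathbf 1,\mathbf 1\rangle\,d\xi.\tag{4}$$

### Negligible operators

A *coefficient* is one of $a_{ij},\nu,a_{ij}^\flat,\nu^\flat$. A *multiplier* is $f(P)$ with a fixed $f\in\mathbb C+C_c^\infty(\mathbb R^n)$. A *word* is a product of coefficients and multipliers.

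An operator is *negligible* if it is a sum of terms $X_1YX_2$, where $X_1,X_2$ are words and $Y$ is either a difference $x-x^\flat$ or the commutator of a multiplier with a coefficient. The numbers of terms and factors are always bounded in terms of $n,\Lambda$.

An operator $X$ is *localized* if $X=1_{\{|P|\le9\Lambda\}}X1_{\{|P|\le9\Lambda\}}$. Localized operators have finite rank. Both notions apply entrywise to matrices. Fix $\zeta\in C_c^\infty$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{|\xi|\le9\Lambda\}$.

**Lemma 1.** Let $E$ be a selfadjoint, negligible, localized matrix. There is $V\in M_+$, independent of $\xi$, such that $\|V\|_p\lesssim\delta$ and $\pm E\le\zeta V\zeta\otimes1$.

*Proof.* Each multiplier has the form $f=\int e^{is\cdot P}d\mu_f(s)$ with $\int(1+|s|)\,d|\mu_f|\lesssim1$. Also $e^{is\cdot P}x=\alpha_{hs}(x)e^{is\cdot P}$, so
$$[f,x]=\int(\alpha_{hs}(x)-x)\,e^{is\cdot P}d\mu_f(s).$$
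Move all exponentials to the right. Each entry of $E$ becomes $\int y_we^{is_w\cdot P}d\mu(w)$, where $\mu\ge0$, $y_w\in M$ and $s_w$ are independent of $\xi$, and
$$\int\|y_w\|_\infty\,d\mu\lesssim1,\qquad\int\|y_w\|_p\,d\mu\lesssim\delta .$$
By polar decomposition,
$$|\langle ye^{is\cdot P}u,v\rangle|\le\langle\alpha_{-hs}(|y|)u,u\rangle+\langle|y^*|v,v\rangle .$$
Let $V$ be twice the sum, over all entries, of $\int(\alpha_{-hs_w}(|y_w|)+|y_w^*|)\,d\mu$. Then $\pm E\le V\otimes1$. Since $E=\zeta E\zeta$, the lemma follows. ∎

## 3. Reduction to model operators

Let $L$ be the form $L[u]=\langle aPu,Pu\rangle-\langle\nu u,u\rangle$. Write $n_-$ for the maximal dimension of a subspace on which a form is negative definite. Then $N(\lambda)=n_-(L(0))$.

Choose smooth $\psi,\vartheta\ge0$ with $\psi^2+\vartheta^2=1$, such that $\psi=1$ for $|\xi|\le6\Lambda$ and $\psi=0$ for $|\xi|\ge7\Lambda$. Put
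$$B=\psi L\psi+\vartheta^2 .$$
This is a sum of words, and $B-1$ is localized.

**Lemma 2.** There is a selfadjoint, negligible, localized $Z$ with $n_-(B)\le n_-(L)\le n_-(B+Z)$.

*Proof.* If $B$ is negative definite on a subspace, then $\psi$ is injective there and $L$ is negative definite on its image. This proves the first inequality.

For the second, put $\mathbf a=\operatorname{diag}(-\nu,a)$ and $w=\mathbf Pu=(u,Pu)$. Then $L[u]=L[\psi u]+L[\vartheta u]+\langle kw,w\rangle$, where
$$k=\mathbf a-\psi\mathbf a\psi-\vartheta\mathbf a\vartheta=[\mathbf a,\psi]\psi+[\mathbf a,\vartheta]\vartheta$$
is negligible. Take a cutoff $0\le\zeta_0\le1$ equal to 1 on $\operatorname{supp}\psi$ and supported in $\{|\xi|\le8\Lambda\}$. Then $(1-\zeta_0)k(1-\zeta_0)=0$ and $1-\zeta_0\le\vartheta$. By Cauchy–Schwarz,
$$\langle kw,w\rangle\ge\langle(k-2\Lambda k^2)\zeta_0w,\zeta_0w\rangle-(2\Lambda)^{-1}\|\vartheta w\|^2 .$$
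Since $|\xi|\ge6\Lambda$ on $\operatorname{supp}\vartheta$, ellipticity gives $L[\vartheta u]-(2\Lambda)^{-1}\|\vartheta w\|^2\ge\|\vartheta u\|^2$. Thus $L\ge B+Z$, with $Z=(\zeta_0\mathbf P)^*(k-2\Lambda k^2)(\zeta_0\mathbf P)$. ∎

We now define the models. Fix $b\in C_c^\infty(\{|\xi|<2\})$ with $0\le b\le1$ and $b=1$ on the unit ball.

**Near zero.** Let $\Omega_0=\{|\xi|<1/(4\Lambda)\}$ and $\varphi(\xi)=b(4\Lambda\xi)\xi$. Regard $\varphi(P)$ as a column operator and put $H_0=\varphi^*a^\flat\varphi-\nu^\flat$. As $|\varphi|\le1/(2\Lambda)$, we have $-\Lambda\le H_0\le-3/(4\Lambda)$.

**Near infinity.** Let $\Omega_\infty=\{|\xi|>3\Lambda\}$. Take a smooth real $\psi_\infty$ equal to $\psi$ on $\Omega_\infty$ and to 0 for $|\xi|\le2\Lambda$. Put $H_\infty=\psi_\infty L\psi_\infty+1-\psi_\infty^2$. By ellipticity, $H_\infty\ge1$.

**Monotone models.** Let $1/(4\Lambda)\le|\eta|\le3\Lambda$ and $e=\eta/|\eta|$. For constants $r\in(0,1)$ and $\kappa>0$, define
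$$\sigma(\xi)=1-b\Big(\frac{\xi-\eta}r\Big),\qquad\varphi(\xi)=\eta+b\Big(\frac{\xi-\eta}{2r}\Big)(\xi-\eta),$$
$$m(\eta+te+\xi')=\kappa\int_0^t\sigma(\eta+t'e+\xi')\,dt'\qquad(\xi'\perp e).$$
On the ball $\{|\xi-\eta|<r\}$ we have $\varphi(\xi)=\xi$ and $m=0$. The model and its symbol are
$$H(\xi)=\varphi(P)^*a^\flat\varphi(P)-\nu^\flat+m(P),\qquad q(\xi)=a^\flat(\varphi(\xi))-\nu^\flat+m(\xi)\in M .$$
The function $m-\kappa\,e\cdot\xi$ is bounded together with all its derivatives. So $H(\xi)$ is selfadjoint on $\operatorname{dom}(e\cdot D)$, and its $\xi$-derivatives of each positive order are uniformly bounded.

We have $|\varphi-\eta|\le4r$ and $|\partial_e\varphi-e|\le C_0\sigma$, where $C_0$ depends only on $b$. Therefore
$$\begin{aligned}\langle\partial_eH\,u,u\rangle&=2\operatorname{Re}\langle a^\flat\varphi u,(\partial_e\varphi)u\rangle+\kappa\langle\sigma u,u\rangle\\&\ge\Big(\frac1{2\Lambda^2}-8r(1+C_0)\Lambda\Big)\|u\|^2-6C_0\Lambda^2\|u\|\|\sigma u\|+\kappa\|\sigma u\|^2 .\end{aligned}$$
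The same computation applies to $q$. Fix $r$ small and $\kappa$ large so that
$$\partial_eH(\xi)\ge\gamma,\qquad\partial_eq(\xi)\ge\gamma\qquad\text{for all }\xi\in\mathbb R^n,\qquad\gamma=\frac1{4\Lambda^2}.\tag{5}$$

Cover the annulus $\{1/(4\Lambda)\le|\xi|\le3\Lambda\}$ by finitely many such balls $\Omega_1,\dots,\Omega_d$, with models $H_j,q_j$. Put $\mathcal I=\{0,1,\dots,d,\infty\}$. Choose smooth $\chi_j\ge0$ supported in $\Omega_j$, $j\in\mathcal I$, with $\sum\chi_j^2=1$.

**Lemma 3.** For $T\in\{B,B+Z\}$ and $j\in\mathcal I$, the operator $H_j\chi_j-\chi_jT$ is negligible and localized.

*Proof.* For the monotone models $m\chi_j=0$, so in all cases the operator is a sum of words. Modulo negligible operators, we may drop $Z$, commute multipliers with coefficients, and replace $x^\flat$ by $x$. What remains is zero, because the scalar functions multiplying $a_{il}$, $\nu$ and $1$ in $H_j$ and in $B$ agree on $\Omega_j$.

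For $j=\infty$, localization holds because $H_\infty-1$ and $T-1$ are localized. For $j\ne\infty$, we use in addition that $\chi_j$ is supported in $\{|\xi|\le4\Lambda\}$ and that a mollified coefficient shifts $P$ by at most 1. ∎

## 4. Density of states of the monotone models

**Lemma 4.** Let $H,q$ be a monotone model and let $\chi\ge0$ be a fixed function in $C_c^\infty(\mathbb R^n)$. For every bounded integrable Borel function $F\ge0$ on $\mathbb R$ and every $V\in M_+$:

(a) $\displaystyle\int\chi(\xi)\,\tau[F(q(\xi))]\,d\xi\lesssim\|F\|_{L^1}$;

(b) $\mathbb E\operatorname{Tr}\big(\zeta V\zeta F(H)\big)\lesssim h^{-n}\,\tau(V)\,\|F\|_{L^1}$;

(c) $\displaystyle\Big|\int\chi(\xi)\Big(\langle F(H(\xi))\mathbf 1,\mathbf 1\rangle-\tau[F(q(\xi))]\Big)d\xi\Big|\lesssim\delta\,\|F\|_{L^1}$.

*Proof.* We use the following consequence of Stieltjes inversion. If $\mu$ is a finite real measure and $|\int(x-z)^{-1}d\mu(x)|\le C$ for all $\operatorname{Im}z<0$, then $\mu$ has a density bounded by $C/\pi$.

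*Step 1: a deformation formula.* Restrict to a line $\xi=\xi'+se$ and write $H(s)$, $q(s)$, $\chi(s)$. For $t\ge0$ and $w\in\mathbb C$, put
$$\hat H=\sum_{k=0}^6\frac{(it)^k}{k!}H^{(k)}(s)+wH^{(7)}(s),$$
and define $\hat q$ in the same way. By (5), there are constants $t_0,c_0\in(0,1)$ such that both imaginary parts are at least $\gamma t/4$ when $t\le t_0$ and $|w|\le c_0t$. For $\operatorname{Im}z<0$, the inverses
$$G=(\hat H-z)^{-1},\qquad\Gamma=(\hat q-z)^{-1}\in M$$
therefore exist and have norm $\lesssim1/t$, uniformly in $z$.

Fix $\beta\in C_c^\infty(-1,1)$ equal to 1 near 0. Put $\tilde\chi=\beta(t/t_0)\sum_{k\le6}(it)^k\chi^{(k)}(s)/k!$ and $\bar\partial=\partial_s+i\partial_t$. Then $\bar\partial\tilde\chi=O(t^6)$. At $w=0$ we have $\bar\partial\hat H=(it)^6H^{(7)}/6!$, so $\bar\partial G=(it)^6\partial_wG/6!$. Integrating $\bar\partial(\tilde\chi G)$ over $t>0$ gives
$$\int\chi(s)(H(s)-z)^{-1}ds=i\iint_{t>0}\Big[(\bar\partial\tilde\chi)\,G+\tilde\chi\,\frac{(it)^6}{6!}\,\partial_wG\Big]_{w=0}ds\,dt.\tag{6}$$
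The same formula holds for $q$ and $\Gamma$. Since $\partial_wG$ and $\partial_w\Gamma$ are $O(t^{-2})$, the right sides are bounded uniformly in $z$. Integration over $\xi'\perp e$ proves (a).

*Step 2: proof of (b).* Apply (6) with translates of a fixed function of $s$ in place of $\chi$. For every unit interval $I$ and every $u\in\mathcal H$ we get
$$\int_I\|F(H(s))^{1/2}u\|^2ds\lesssim\|F\|_{L^1}\|u\|^2 .$$
For a $C^1$ family $u(s)$, write $u(s)=u(s_0)+\int_{s_0}^su'$, apply Minkowski's inequality, and average over $s_0\in I$. This gives
$$\int_I\|F(H(s))^{1/2}u(s)\|^2ds\lesssim\|F\|_{L^1}\int_I\big(\|u\|^2+\|u'\|^2\big)ds.$$
Take $u(\xi)=\zeta(hD+\xi)V^{1/2}\mathbf 1$. Expanding in the basis $U^k$,
$$\int_{\mathbb R^n}\big(\|u\|^2+\|\partial_eu\|^2\big)d\xi=\big(\|\zeta\|_{L^2}^2+\|\partial_e\zeta\|_{L^2}^2\big)\,\tau(V).$$
Sum over unit intervals, integrate over $\xi'$, and apply (4) to $V^{1/2}\zeta F(H)\zeta V^{1/2}$. This proves (b).

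*Step 3: proof of (c).* On smooth elements of $M$ consider the submultiplicative, $*$-invariant norm
$$|||x|||=\|x\|_\infty+\sum_j\big(\delta^{-1/2}\|hD_jx\|_2+\delta^{-1}\|hD_jx\|_1\big).$$
By (2), the mollified coefficients have norm $\lesssim1$. The element $\Gamma$ is smooth and $D_j\Gamma=-\Gamma(D_j\hat q)\Gamma$. Hence $|||\Gamma|||\lesssim t^{-2}$.

Let $f$ have bounded first and second derivatives, and put $f^\circ=f(P)-f(\xi)$. Then $f(\xi+hk)-f(\xi)$ is $O(|hk|)$, and it also equals $\nabla f(\xi)\cdot hk+O(|hk|^2)$. So $X=f^\circ$ satisfies
$$\|Xx\|_2+\|X^*x\|_2\lesssim\delta^{1/2}|||x|||,\qquad|\langle Xx,y\rangle|\lesssim\delta\,|||x|||\;|||y|||\tag{7}$$
for smooth $x,y$. In the second bound, the linear Taylor term is controlled by $\|hDx\|_1\|y\|_\infty$ and the quadratic one by $\|hDx\|_2\|hDy\|_2$.

Suppose that $f_1,f_2$ are in addition bounded, and that $v$ is a mollified coefficient. Then (7) also holds for
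$$f_1(P)vf_2(P)-f_1(\xi)vf_2(\xi)=f_1(\xi)\,vf_2^\circ+f_2(\xi)\,f_1^\circ v+f_1^\circ vf_2^\circ .$$
For the first two terms, use submultiplicativity. For the pairing with the last term, use the first bound in (7) twice. It follows that (7) holds for $X=\hat H-\hat q$.

Regarding $\Gamma$ and $\Gamma^*$ as vectors, we have $G\mathbf 1=\Gamma-GX\Gamma$ and $G^*\mathbf 1=\Gamma^*-G^*X^*\Gamma^*$. Hence
$$\langle G\mathbf 1,\mathbf 1\rangle-\tau(\Gamma)=-\langle X\Gamma,\Gamma^*\rangle+\langle GX\Gamma,X^*\Gamma^*\rangle=O(\delta t^{-5}).$$
The left side is holomorphic in $|w|<c_0t$, so its $w$-derivative at 0 is $O(\delta t^{-6})$. Subtract the two versions of (6) and integrate over $\xi'$. The signed measure appearing in (c) then has Stieltjes transform $O(\delta)$, uniformly for $\operatorname{Im}z<0$. This proves (c). ∎

## 5. A perturbation lemma

The next lemma does not require $E$ to be small in operator norm.

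**Lemma 5.** Let $H$ be selfadjoint, $z=x+iy$ with $y\neq0$, and $R=(H-z)^{-1}$. Let $E,W$ be selfadjoint and of finite rank, with $\pm E\le W$. For $1\le p\le2$,
$$\big\|(H+E-z)^{-1}-R+RER\big\|_{S_1}\le12\,|y|^{-1}\operatorname{Tr}\big(W^p|R|^p\big).$$

*Proof.* Write $R=GUG$, where $G=|R|^{1/2}$ and $U$ is unitary. Note that $\|G\|^2\le|y|^{-1}$.

Let $\mu_i$ be the nonzero eigenvalues of $A=GEG$, with orthonormal eigenvectors $e_i$. Since $|\mu_i|\le\langle GWGe_i,e_i\rangle$, convexity and (1) give
$$\Sigma:=\sum|\mu_i|^p\le\operatorname{Tr}(GWG)^p\le\operatorname{Tr}(W^p|R|^p).$$
Each $e_i$ equals $Gv_i$ for some $v_i$. As $G$ is injective with dense range, $E=\sum\mu_i\langle\cdot,v_i\rangle v_i$. Let $E_0$ be the part of this sum with $|\mu_i|\le1/2$, and put $A_0=GE_0G$.

The difference $(H+E-z)^{-1}-(H+E_0-z)^{-1}$ has rank at most $4\Sigma$ and norm at most $2/|y|$. So its trace norm is at most $8\Sigma/|y|$.

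Next, $R(E-E_0)R=GU(A-A_0)UG$ has trace norm at most $|y|^{-1}\sum_{|\mu_i|>1/2}|\mu_i|\le2\Sigma/|y|$.

Finally, $\|A_0\|\le1/2$, and the resolvent identity gives $(H+E_0-z)^{-1}=GU(1+A_0U)^{-1}G$. Therefore
$$(H+E_0-z)^{-1}-R+RE_0R=GU(A_0U)^2(1+A_0U)^{-1}G .$$
This has trace norm at most $2|y|^{-1}\sum_{|\mu_i|\le1/2}\mu_i^2\le2\Sigma/|y|$. Adding the three bounds proves the lemma. ∎

## 6. Proof of Theorem A

### Step 1: smoothing and averaging

Let $T\in\{B,B+Z\}$. Since $T$ is a sum of words, there are constants $C_1\ge1$ and $C_2\ge\Lambda$ such that $\|T(\xi)\|\le C_2$ and $\|T(\xi)-T(0)\|\le C_1h$ on $[0,h]^n$. We may assume $2C_1\delta\le1/(4\Lambda)$.

Put $\ell(x)=(x^2+\delta^2)^{1/2}$. Choose $f_\pm\in C_c^\infty(-C_2-1,1)$ with $0\le f_\pm\le1$ such that:

- $f_+=1$ on $[-C_2,C_1\delta]$ and $f_+=0$ on $[2C_1\delta,\infty)$;
- $f_-=1$ on $[-C_2,-2C_1\delta]$ and $f_-=0$ on $[-C_1\delta,\infty)$;
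- $\|f_\pm'\|_{L^1}\lesssim1$ and $|f_\pm^{(k)}|\lesssim\ell^{-k}$ for $k\le4$.

Lemma 2 and min–max give
$$\mathbb E\operatorname{Tr}f_-(B)\le N(\lambda)\le\mathbb E\operatorname{Tr}f_+(B+Z).$$
So it suffices to prove, for $f=f_\pm$ and either choice of $T$, that
$$\mathbb E\operatorname{Tr}f(T)=h^{-n}c(a,\nu)+O\big(h^{-n}\delta(p-1)^{-2}\big).\tag{8}$$
Note that $f(H_0)=1$ and $f(H_\infty)=f'(H_0)=f'(H_\infty)=0$.

### Step 2: compression

On $\mathcal H^{\mathcal I}$ put $H=\bigoplus_jH_j$. The map $Ju=(\chi_ju)_j$ is an isometry from $\mathcal H$ into $\mathcal H^{\mathcal I}$, with range in $\operatorname{dom}H$. Let $\Pi=JJ^*$, $\Pi^\perp=1-\Pi$ and $S=2\Pi-1$.

By Lemma 3, $Y=HJ-JT$ is negligible and localized. So are the selfadjoint matrices
$$E_1=JTJ^*-\Pi H\Pi=-\Pi YJ^*,$$
$$E_2=\Pi^\perp H\Pi+\Pi H\Pi^\perp=\Pi^\perp YJ^*+JY^*\Pi^\perp .$$
With respect to $\operatorname{ran}\Pi\oplus\operatorname{ran}\Pi^\perp$ we have
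$$\begin{gathered}H-E_2=\Pi H\Pi\oplus\Pi^\perp H\Pi^\perp,\qquad H-E_2+E_1=JTJ^*\oplus\Pi^\perp H\Pi^\perp,\\ H-2E_2=SHS.\end{gathered}\tag{9}$$
By Lemma 1, there is $V\in M_+$ with $\|V\|_p\lesssim\delta$ such that $W=\zeta V\zeta\otimes1$ satisfies
$$\pm E\le W\qquad\text{for all }E\in\mathcal E:=\{E_1,\ -E_2,\ -2E_2,\ E_1-E_2\}.$$

### Step 3: Taylor remainders

For $z=x+iy$ put $\tilde f(z)=\beta(y/\ell(x))\sum_{k\le3}f^{(k)}(x)(iy)^k/k!$ and $\Phi=(2\pi)^{-1}(\partial_x+i\partial_y)\tilde f$. Then $\Phi$ is supported where $x\in\operatorname{supp}f$ and $|y|\le\ell(x)$, and $|\Phi|\lesssim|y|^3\ell^{-4}$. The Helffer–Sjöstrand formula [DS] states that
$$f(A)=\iint\Phi(z)\,(A-z)^{-1}dx\,dy$$
for every selfadjoint $A$. With $R=(H-z)^{-1}$, define the trace class operators
$$\mathcal D(E)=-\iint\Phi\,RER\,dx\,dy,\qquad\mathcal R(E)=f(H+E)-f(H)-\mathcal D(E).$$
The map $\mathcal D$ is linear, and $\operatorname{Tr}\mathcal D(E)=\operatorname{Tr}(f'(H)E)$.

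We claim that, on $\operatorname{supp}\Phi$,
$$\mathbb E\operatorname{Tr}(W^p|R|^p)\le\sum_j\mathbb E\operatorname{Tr}\big(\zeta V^p\zeta\,|H_j-z|^{-p}\big)\lesssim\frac{h^{-n}\delta^p}{p-1}\,\ell(x)\,|y|^{-p}.$$
The first inequality is (1). For $1\le j\le d$, apply Lemma 4(b) with $F(t)=|t-z|^{-p}$, whose integral is $\lesssim|y|^{1-p}/(p-1)$.

For $j\in\{0,\infty\}$, formula (4) gives $\mathbb E\operatorname{Tr}(\zeta V^p\zeta)\lesssim h^{-n}\delta^p$. It remains to see that $\|(H_j-z)^{-1}\|^p\lesssim\ell|y|^{-p}$. If $|x|\le1/(4\Lambda)$, the resolvent is bounded, while $|y|\le\ell\lesssim1$. Otherwise $\ell\gtrsim1$, and the trivial resolvent bound suffices. This proves the claim.

Lemma 5 now gives, for $E\in\mathcal E$,
$$\mathbb E\|\mathcal R(E)\|_{S_1}\lesssim\frac{h^{-n}\delta^p}{p-1}\int\ell^{-3}\int_0^{\ell}y^{2-p}\,dy\,dx\lesssim\frac{h^{-n}\delta^p}{p-1}\int_{\mathbb R}\ell^{-p}dx\lesssim\frac{h^{-n}\delta}{(p-1)^2}.\tag{10}$$
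Also, by Lemma 4(b),
$$\mathbb E\,|\operatorname{Tr}(f'(H)E_1)|\le\mathbb E\operatorname{Tr}(|f'|(H)\,W)\lesssim h^{-n}\delta.\tag{11}$$

### Step 4: cancellation of the first-order term

The projection $\Pi$ differs by a finite-rank operator from the projection onto the summand $j=\infty$. Since $f(H_\infty)=0$, the operator $\Pi f(H)$ has finite rank. The first two identities in (9) give
$$\operatorname{Tr}f(T)=\operatorname{Tr}\Pi f(H-E_2)+\operatorname{Tr}\big[f(H-E_2+E_1)-f(H-E_2)\big].$$
The third identity, together with $S\Pi=\Pi S=\Pi$, gives $\operatorname{Tr}\Pi f(H-2E_2)=\operatorname{Tr}\Pi f(H)$. Equivalently,
$$\operatorname{Tr}\Pi\mathcal D(E_2)=\tfrac12\operatorname{Tr}\Pi\mathcal R(-2E_2).$$
Combining these identities,
$$\begin{aligned}\operatorname{Tr}f(T)-\operatorname{Tr}\Pi f(H)={}&\operatorname{Tr}(f'(H)E_1)+\operatorname{Tr}\big[\mathcal R(E_1-E_2)-\mathcal R(-E_2)\big]\\&+\operatorname{Tr}\Pi\big[\mathcal R(-E_2)-\tfrac12\mathcal R(-2E_2)\big].\end{aligned}$$
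By (10) and (11), the average of the right side is $O(h^{-n}\delta(p-1)^{-2})$.

### Step 5: the main term

By (4),
$$\mathbb E\operatorname{Tr}\Pi f(H)=\sum_j\mathbb E\operatorname{Tr}\big(\chi_jf(H_j)\chi_j\big)=h^{-n}\sum_j\int\chi_j(\xi)^2\langle f(H_j(\xi))\mathbf 1,\mathbf 1\rangle\,d\xi .$$
We compare the $j$-th integral with $\int\chi_j^2\,\tau[1_{(-\infty,0)}(a^\flat(\xi)-\nu^\flat)]\,d\xi$.

For $j=0,\infty$ the two are equal, because $a^\flat(\xi)-\nu^\flat$ is negative on $\Omega_0$ and positive on $\Omega_\infty$.

For $1\le j\le d$, Lemma 4(c) replaces $\langle f(H_j)\mathbf 1,\mathbf 1\rangle$ by $\tau[f(q_j)]$ with error $O(\delta)$. On $\Omega_j$ we have $q_j=a^\flat(\xi)-\nu^\flat\ge-C_2$. On $[-C_2,\infty)$, the functions $f$ and $1_{(-\infty,0)}$ differ only on an interval of length $O(\delta)$. So Lemma 4(a) replaces $f$ by $1_{(-\infty,0)}$ with a further error $O(\delta)$.

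Summing over $j$ and using (3), we obtain $\mathbb E\operatorname{Tr}\Pi f(H)=h^{-n}(c(a,\nu)+O(\delta))$. With Step 4, this proves (8) and Theorem A. ∎

## 7. Proof of Theorem C

On the ordinary torus, the theorem is Corollary B(1) with $\theta=0$, $\nu=\sqrt{\det g}$ and $a=\nu g^{-1}$. For smooth metrics on $X$, it is the classical theorem [Hö]. We pass from a smooth metric to $g$ one chart at a time.

Take a smooth metric $g_0$ and a smooth partition of unity $\phi_1,\dots,\phi_m$, each $\phi_i$ supported in a coordinate ball. Put $g_i=g_0+(\phi_1+\dots+\phi_i)(g-g_0)$, so that $g_m=g$. Let $A_i$ be a neighbourhood of $\operatorname{supp}\phi_i$ that is relatively compact in its ball.

Embed this ball in $\mathbb T^n$. Interpolate $g_{i-1}$ and $g_i$ with the flat metric, using the same cutoff, equal to 1 near $\overline{A_i}$. This gives metrics $g_i'$ and $g_i''$ on $\mathbb T^n$. They satisfy the hypotheses of the theorem and agree off $\operatorname{supp}\phi_i$.

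Let $\rho\ge0$ be an even Schwartz function with integral 1, positive on $[-1,1]$, with Fourier support in $[-\varepsilon,\varepsilon]$. Extend each counting function to an odd function on $\mathbb R$, and put
$$\mathcal S_g(\lambda)=(N_g*\rho)(\lambda)=\operatorname{Tr}F_\lambda\big(\sqrt{\Delta_g}\big),\qquad F_\lambda=1_{(-\lambda,\lambda)}*\rho .$$
The operator $F_\lambda(\sqrt{\Delta_g})$ is a superposition of the operators $\cos(t\sqrt{\Delta_g})$ with $|t|\le\varepsilon$. Finite propagation speed holds for bounded measurable elliptic coefficients, by the local energy inequality. So $\operatorname{Tr}(1_AF_\lambda(\sqrt{\Delta_g})1_A)$ depends only on the metric in a $C\varepsilon$-neighbourhood of $A$.

Split each trace over $A_i$ and its complement. For small $\varepsilon$ we get
$$\mathcal S_{g_i}-\mathcal S_{g_{i-1}}=\mathcal S_{g_i''}-\mathcal S_{g_i'} .$$
The volumes satisfy the same identity. Summing over $i$ and using the two known cases gives $\mathcal S_g(\lambda)=c_g\lambda^n+O(\lambda^{n-1})$, where $c_g=(2\pi)^{-n}|\mathbb B^n|\operatorname{Vol}_g(X)$.

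Since $N_g$ is monotone,
$$\Big(\min_{[-1,1]}\rho\Big)\big(N_g(\lambda+1)-N_g(\lambda)\big)\le\mathcal S_g(\lambda+1)-\mathcal S_g(\lambda)=O\big((1+|\lambda|)^{n-1}\big).$$
The rapid decay of $\rho$ now gives $N_g-N_g*\rho=O(\lambda^{n-1})$. ∎

## 8. Proof of Theorem D

We use coefficients that are functions of $U_1$. Since $U_1U^k=U^{k+e_1}$, the map $U^k\mapsto e^{ik\cdot x}$ identifies $\Delta$ with the corresponding operator on $(\mathbb R/2\pi\mathbb Z)^n$, whose coefficients depend only on $x_1$. The quantities $c(a,\nu)$ and $\omega_p$ are unchanged. So we may take $\theta=0$.

**Part 1.** We use the classical concentration of spherical harmonics near the equator. Let $g=dx_1^2+w(x_1)^2dx_2^2$, where $w>0$ is smooth and periodic, and $w=\cos x_1$ for $|x_1|\le1$. This band is isometric to a zone of the round sphere.

For large $l$ and $0.9\,l\le m\le l$, let $Y=y(x_1)e^{imx_2}$ be the normalized spherical harmonic of degree $l$. On the sphere, $m^2/\cos^2x_1-l(l+1)\ge l^2/100$ for $|x_1|\ge1/2$. Take a smooth real $\phi(x_1)$ equal to 0 for $|x_1|\le1/2$ and to 1 for $|x_1|\ge3/4$. The identity
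$$\int_{S^2}\big(|\nabla(\phi Y)|^2-l(l+1)|\phi Y|^2\big)=\int_{S^2}|\nabla\phi|^2|Y|^2$$
shows that $\partial_1Y$ and $lY$ are bounded in $L^2(\{|x_1|\ge3/4\})$.

Cut $Y$ off in the region $3/4\le|x_1|\le1$. This gives a function $u$ on the torus with $\|u\|=1-o(1)$ and $\|(\Delta-l(l+1))u\|=O(1)$. Different values of $m$ belong to orthogonal invariant subspaces of $\Delta$. So at least $l/10$ eigenvalues lie within $O(1)$ of $l(l+1)$.

Thus $N$ increases by at least $l/10$ on an interval where $c\lambda^2$ increases by $O(1)$. The remainder is therefore not $o(\lambda)$.

**Part 2.** Choose $A>1$ large, and then $v>0$, so that
$$v^2<\frac{1+2A}{1+A},\qquad v^n>\frac{1+2^{n/2}}2 .$$
Put $\lambda_j=j!$, $l_j=\lambda_j^{-s}$ and $K_j=\lceil Q\lambda_jl_j\rceil$, where $Q$ is a large constant fixed below. For $j\ge j_0$, with $j_0$ large, place consecutive intervals $I_j$ of length $l_j$ in $(0,2\pi)$. Cut $I_j$ into $2K_j$ equal pieces, and let $F$ be the union, over all $j$, of every second piece.

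Set $(a,\nu)=(A\cdot\mathrm{Id},2A)$ for $x_1\in F$, and $(a,\nu)=(\mathrm{Id},1)$ otherwise. With constants now allowed to depend on the construction,
$$\omega_p(t)^p\lesssim\sum_j\min(l_j,tK_j)\lesssim t^s,\qquad c(a,\nu)=\frac{|\mathbb B^n|}{2\pi}\big(2\pi-|F|+2^{n/2}|F|\big).$$

We bound $N(\lambda_j)$ from below by Dirichlet bracketing in $x_1$. On a slab of width $l\le2\pi$, separation of variables shows that the flat Dirichlet Laplacian has
$$(2\pi)^{-1}|\mathbb B^n|\,l\,\mu^n+O(\mu^{n-1})\tag{12}$$
eigenvalues below $\mu^2$, uniformly in $l$, for $\mu\ge1$.

Discard $\bigcup_{i>j}I_i$, which has length $o(l_j)$. The complement of $\bigcup_{i\ge j}I_i$ consists of $O(1+\sum_{i<j}K_i)=o(\lambda_j^{1-s})$ slabs with constant coefficients. By (12), these contribute their share of $c(a,\nu)\lambda_j^n$ up to $o(\lambda_j^{n-s})$.

On the slab over $I_j$, let $u\ne0$ lie in the span of the flat Dirichlet eigenfunctions with eigenvalue below $v^2\lambda_j^2$. If $w$ is $u$ or one of the $\partial_iu$, then $\|\partial_1w\|\le v\lambda_j\|w\|$. The function $1_F-\frac12$ has a primitive on $I_j$ that vanishes at both ends and is bounded by $1/(4Q\lambda_j)$. Integration by parts gives
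$$\Big|\int\big(1_F-\tfrac12\big)|w|^2\Big|\le\frac v{2Q}\|w\|^2 .$$
So the Rayleigh quotient of $u$ is at most $v^2\lambda_j^2\big(\frac{1+A}{1+2A}+O(1/Q)\big)$, with an implied constant depending only on $A$ and $v$. Fix $Q$ so that this is below $\lambda_j^2$.

Counting these trial functions by (12), we obtain
$$N(\lambda_j)-c(a,\nu)\lambda_j^n\ge\frac{|\mathbb B^n|}{2\pi}\Big(v^n-\frac{1+2^{n/2}}2-o(1)\Big)\lambda_j^{n-s}.$$
By the choice of $v$, the remainder is not $o(\lambda^{n-s})$. ∎
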